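\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{{\bf Remark}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vark}{\varkappa}
\newcommand{\g}{\gamma}
\newcommand{\n}{\nabla}
\newcommand{\A}{{\mathbf A}}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\cR}{{\mathcal R}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\essinf}{ess\,inf}

\begin{document}

\title{Two-sided pointwise estimates for the parabolic $p$-Laplacian
equation with measure via an intrinsic potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

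\begin{abstract}
Nonnegative supersolutions of evolution equations of $p$-Laplace type are
bounded from above and from below by one nonlinear potential of the measure
on the right hand side. This holds for all $p>\frac{2N}{N+1}$, $p\ne2$, and
for measurable coefficients. For $1<p\le\frac{2N}{N+1}$ no estimate of this
kind is possible.
\end{abstract}

\section{Introduction and main results}

By a theorem of Kilpel\"ainen and Mal\'y \cite{KiMa}, a nonnegative
$p$-superharmonic function $u$ in $B_{3R}(x)$ with $-\Delta_pu=\mu$ satisfies
\begin{equation}\label{KM}
cW^\mu(x,R)\le u(x)\le C\inf_{B_R(x)}u+CW^\mu(x,2R),
\end{equation}
where
$W^\mu(x,R)=\int_0^R\big(\rho^{p-N}\mu(B_\rho(x))\big)^{1/(p-1)}d\rho/\rho$
is the Wolff potential. Versions for other elliptic operators are in
\cite{Lab,TW}. Having the same potential on both sides is what leads to
necessary and sufficient conditions for solvability, as in \cite{PV}. In the
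parabolic case upper estimates were found for $p=2$ in \cite{DM}, and for
time-independent measures in \cite{LSS11} ($p>2$) and \cite{LS} ($p<2$); see
\cite{KuMi} for gradient estimates. Liskevich, Skrypnik and Sobol \cite{LSS}
treated time-dependent measures for $p\ge2$ by means of a parabolic potential
$P^\mu_p$. That potential gives no lower bound: it can be infinite at a point
where the solution vanishes (Remark~\ref{rem}).

In this paper we prove the parabolic counterpart of both inequalities in
\eqref{KM}, for arbitrary measures, in the degenerate and in the
supercritical singular case. For $p>2$ our upper estimate implies that of
\cite{LSS}.

The closest earlier work is the recent proof by Avelin and Parviainen
\cite{AP} of the Wiener criterion for $u_t=\Delta_pu$, in the same range of
$p$. The terms of their Wiener series have the same shape as the terms of our
potential, with a capacity in place of $\mu$, and they estimate capacitary
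potentials from above and below in terms of that series. These potentials are
bounded supersolutions of the model equation. Here we estimate general,
possibly unbounded, solutions in terms of their own measure, the coefficients
are only measurable, and in the upper estimate the measure may change sign.

We consider the equation
\begin{equation}\label{e0}
u_t-\dv\A(x,t,u,\n u)=\mu\quad\text{in }\Omega\times I,
\end{equation}
where $\Omega\subset\R^N$ is a domain, $I$ is an open interval, $\mu$ is a
signed Radon measure, and $\A$ is a Carath\'eodory function with
\begin{equation}\label{str}
\A(x,t,u,\zeta)\cdot\zeta\ge c_0|\zeta|^p,\qquad
|\A(x,t,u,\zeta)|\le c_1|\zeta|^{p-1}.
\end{equation}
Except in Proposition~\ref{sub}, we assume that
\[
p\ne2,\qquad k:=N(p-2)+p>0,\quad\text{that is, }p>\tfrac{2N}{N+1}.
\]
The letter $\g\ge1$ denotes constants depending only on the \emph{data}
$N,p,c_0,c_1$.

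A \emph{weak solution} is a function
$u\in L^p_{loc}(I;W^{1,p}_{loc}(\Omega))$ satisfying \eqref{e0} in the sense
of distributions. We call $u$ a \emph{solution} if it is a weak solution (we
then put $u_n=u$, $\mu_n=\mu$), or if there are weak solutions $u_n$ with
right hand sides $\mu_n$ such that $u_n\to u$ in $L^r_{loc}$ for
$1\le r<p-1+\frac pN$ and $(\mu_n)_\pm\to\mu_\pm$ weakly. If $u_n\ge0$ and
$\mu_n\ge0$, we call $u$ a \emph{nonnegative supersolution}. This covers the
solutions obtained by approximation as in \cite{BG}, and in particular the
Barenblatt solution.

Given $(y,s)$, write $B_\rho=B_\rho(y)$ for the open ball and
$Q_{\rho,\tau}=B_\rho\times(s-\tau,s)$. By $u(y,s)$ we mean
\begin{equation}\label{value}
u(y,s):=\sup\big\{a:\ |\{u<a\}\cap Q_{\rho,\rho^p}|=o(\rho^{N+p})
\text{ as }\rho\to0\big\}.
\end{equation}
This is the usual value at each Lebesgue point for these cylinders, hence
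almost everywhere. We prove the lower bounds for the essential lower limit of
$u(x,t)$ as $(x,t)\to(y,s)$, $t<s$, which does not exceed \eqref{value}. So
all the results also hold at every point for that representative, which is
the customary one for supersolutions.

\medskip
{\bf The intrinsic potential.} For $\rho,\tau>0$ let
\[
\eps_{\rho,\tau}:=(\rho^p/\tau)^{\frac1{p-2}}.
\]
Up to constant factors, $\eps_{\rho,\tau}$ and $\rho^N\eps_{\rho,\tau}$ are
the height and the mass of the Barenblatt solution which has width $\rho$ at
time $\tau$. For $\mu\ge0$, call a radius $\rho$ \emph{admissible} for
$(\mu,\tau)$ if
\begin{equation}\label{adm}
\mu\big(B_\rho\times(s-\tau,s-\tfrac\tau2]\big)\ge\rho^N\eps_{\rho,\tau}.
\end{equation}
For $R,\theta\in(0,\infty]$, with $\sup\emptyset=0$, define
\begin{equation}\label{pot}
\begin{split}
H^\mu(\tau;R)&:=\sup\{\eps_{\rho,\tau}:\ \rho\le R
\text{ is admissible for }(\mu,\tau)\},\\
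\W^\mu(y,s;R,\theta)&:=\sum_{i\in\mathbb Z,\ 2^{-i}\le\theta}H^\mu(2^{-i};R),
\end{split}
\end{equation}
and $\W^\mu(y,s):=\W^\mu(y,s;\infty,\infty)$. The potential increases with
$\mu$, $R$ and $\theta$, and depends only on the restriction of $\mu$ to
$Q_{R,\theta}$. If $\mu$ is independent of time, \eqref{adm} reads
$\eps_{\rho,\tau}\le(\frac12\rho^{p-N}\mu(B_\rho))^{1/(p-1)}$, and one
recognizes the integrand of the Wolff potential.

\medskip
Our main result concerns the Cauchy problem, the initial datum being regarded
as a part of $\mu$. Nothing is assumed about $u$ or $\mu$ as $|x|\to\infty$.

\begin{theorem}\label{main}
Let $u$ be a nonnegative supersolution of \eqref{e0} in
$\R^N\times(-\infty,s)$ which vanishes for all sufficiently negative $t$.
Then, for every $y\in\R^N$,
\[
\g^{-1}\W^{\mu/\g}(y,s)\le u(y,s)\le\g\,\W^{\g\mu}(y,s).
\]
If $p<2$, then $\g^{-1}\W^{\mu}(y,s)\le u(y,s)\le\g\,\W^{\mu}(y,s)$.
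\end{theorem}

Each of the two inequalities has a local form.

\begin{theorem}\label{upper}
Let $u$ be a solution of \eqref{e0} in $Q_{R,\theta}$, $R,\theta<\infty$. Then
\[
u(y,s)\le\g\big\{\eps_{R,\theta}+{\mathcal M}
+\W^{\g\mu_+}(y,s;R,\theta)\big\},
\]
where
\[
{\mathcal M}:=
\begin{cases}
\displaystyle R^{-N-p}\iint_{Q_{R,\theta}}u_+^{p-1}dx\,dt,&p>2,\\[3mm]
\displaystyle\Big(\theta^{-\frac{N+p}p}\iint_{Q_{R,\theta}}u_+\,dx\,dt
\Big)^{\frac pk},&p<2.
\end{cases}
\]
The same holds for $-u$, with $u_-,\mu_-$ in place of $u_+,\mu_+$.
\end{theorem}

\begin{theorem}\label{lower}
There is $\g$ such that every nonnegative supersolution of \eqref{e0} in
$Q_{\g R,2\theta}$ satisfies
$u(y,s)\ge\g^{-1}\W^{\mu/\g}(y,s;R,\theta)$.
\end{theorem}

The upper estimates are proved by a variant of the level iteration of
\cite{KiMa,LSS}. For $p>2$ we carry through the iteration a bound on the
growth of $u$ over all large balls, of the kind used for the Cauchy problem
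in \cite{DH}. This replaces the decomposition and comparison arguments of
\cite{AP}, and uses no comparison principle. The proof of
Theorem~\ref{lower} has the same scheme as the sufficiency proof in
\cite{AP}: mass produces positivity, and the gains are added along nested
cylinders.

As in \eqref{KM}, the integral of $u$ can be replaced by an infimum.

\begin{corollary}\label{cor}
There is $\g$ with the following property. Let $u$ be a nonnegative
supersolution in $B_{\g R}\times(s-4\theta,s+\theta)$ whose essential infimum
over $B_R\times(s+\frac34\theta,s+\theta)$ is at most
$\g^{-1}\eps_{R,\theta}$. Then
\[
\g^{-1}\W^{\mu/\g}(y,s;R,\theta)\le u(y,s)\le
\g\big\{\eps_{R,\theta}+\W^{\g\mu}(y,s;R,\theta)\big\}.
\]
\end{corollary}

The restriction $k>0$ cannot be removed, even by changing the potential. The
reason is the familiar fact that for $k\le0$ point masses do not diffuse;
compare \cite{BF}. Let $u_f$ denote the solution of $u_t-\Delta_pu=f$ in
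$\R^N\times(0,\infty)$ with zero initial datum.

\begin{proposition}\label{sub}
Let $1<p\le\frac{2N}{N+1}$, and let $\mu\ge0$ have compact support in
$\R^N\times(0,\infty)$. There are $0\le f_n\in C_c^\infty(\R^N\times(0,\infty))$
such that $f_n\to\mu$ weakly and $u_{f_n}\to0$ a.e. Hence, if
$F(\mu;y,s)\ge0$ is weakly lower semicontinuous in $\mu$ and
$F(f;\cdot)\le u_f$ a.e.\ for all such smooth $f$, then $F(\mu;\cdot)=0$ a.e.
The lower estimate of Theorem~\ref{main} fails for every $\g$.
\end{proposition}

\begin{remark}\label{rem}
In items 1--3 let $p>2$.
\begin{enumerate}
\item The potential of \cite{LSS} is
$P_p^\mu(y,s;R)=\sum_{j\ge0}D_p(2^{-j}R)$, where
\[
D_p(r)=\inf_{a>0}\Big\{(p-2)a^{-\frac1{p-2}}
+\frac{\mu\big(B_r\times(s-ar^p,s+ar^p)\big)}{2(p-1)^{p-1}r^N}\Big\}.
\]
Let $\rho$ be admissible for $(\g\mu,\tau)$ and $r/2<\rho\le r=2^{-j}R$. If
$ar^p<\tau$, the first term in the braces is at least $(p-2)\eps_{r,\tau}$.
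Otherwise the second term is at least $\eps_{r,\tau}/\g'$, with $\g'$
depending on the data. So, enlarging $\g'$,
$\eps_{\rho,\tau}\le\eps_{r,\tau}\le\g'D_p(r)$. For fixed $r$ the numbers
$\eps_{r,2^{-i}}$ form a geometric progression. Summing first over $i$ and
then over $j$, we get
\[
\W^{\g\mu}(y,s;R,\theta)\le\g''P_p^\mu(y,s;R).
\]
Next, for $\lambda>0$ put
\[
D=\eps_{R,\theta}+\Big(R^{-N-p}\iint_{Q_{R,\theta}}
u_+^{(1+\lambda)(p-1)}dx\,dt\Big)^{\frac1{1+\lambda(p-1)}}.
\]
Apply Theorem~\ref{upper} with $R^pD^{2-p}\le\theta$ in place of $\theta$,
and use $u_+^{p-1}\le D^{p-1}+D^{-\lambda(p-1)}u_+^{(1+\lambda)(p-1)}$. This
gives $u(y,s)\le\g(D+P_p^{\mu_+}(y,s;R))$, which is the estimate of
\cite[Theorem 1.1]{LSS}, now with a constant independent of $\lambda$.

\item Let $\rho_j=2^{-j}$, and let $\mu$ consist of the masses $\rho_j^N$,
$j\ge j_0$, placed at points $(x_j,s-\rho_j^{2p})$ with $|x_j-y|=\rho_j/2$.
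Then $\inf_{j\ge j_0}D_p(\rho_j)>0$, so $P_p^\mu(y,s;1)=\infty$. Each time
layer in \eqref{adm} contains at most one of the masses. If it contains the
$j$th, a radius admissible for $(\g\mu,\tau)$ must satisfy $\rho>\rho_j/2$
and $\g\rho_j^N\ge\rho^N(\rho^p/2\rho_j^{2p})^{1/(p-2)}$. For large $j_0$
this is impossible. Then $\W^{\g\mu}(y,s)=0$, and $u(y,s)=0$ by
Theorem~\ref{main}.

\item The constants inside the potential cannot be dropped. If
$\A=a|\zeta|^{p-2}\zeta$ and $\mu$ is a Dirac mass, the support of the
Barenblatt solution depends on $a\in[c_0,c_1]$. So no single function of
$(\mu,y,s)$ is comparable to all these solutions.

\item We do not treat $p=2$, and we do not claim that $\g$ stays bounded as
$p\to2$. For $p=2$ a weak solution of \eqref{e0} solves a linear equation
with measurable coefficients, and the counterpart of Theorem~\ref{main} is
provided by Aronson's Gaussian bounds \cite{Ar}.
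\end{enumerate}
\end{remark}

Theorems~\ref{upper} and \ref{lower} are proved in Sections~\ref{s2} and
\ref{s3}, and the remaining statements in Section~\ref{s4}.

\section{Proof of Theorem~\ref{upper}}\label{s2}

The class of equations \eqref{e0}--\eqref{str} is invariant under adding a
constant to $u$, and under the scaling
\begin{equation}\label{scale}
u\mapsto d^{-1}u(y+\rho x,\,t_1+\rho^pd^{2-p}t),
\end{equation}
which divides masses by $d\rho^N$. Passing to a subsequence, we assume that
$u_n(t)\to u(t)$ in $L^1_{loc}(\Omega)$ for a.e.\ $t$. We call $t$
\emph{regular} if this convergence holds, $t$ is a Lebesgue point of each
$u_n:I\to L^1_{loc}(\Omega)$, and none of $|\mu|,|\mu_n|$ charges
$\Omega\times\{t\}$. Almost every $t$ is regular.

Since $k>0$, we can fix $\chi$ with $(2-p)_+<\chi<\min\{1,\frac pN\}$. By the
H\"older and Sobolev inequalities, on a ball $B$ of fixed radius,
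\begin{equation}\label{sob}
\int_B|g|^pf^\chi dx\le\g\int_B|\n g|^pdx\,\Big(\int_Bf\,dx\Big)^\chi,
\qquad g\in W^{1,p}_0(B),\ f\ge0.
\end{equation}
Fix $0<\lambda<\min\{\chi,p-1\}$ so small that the numbers
\[
q:=(1+\lambda)(p-1),\qquad q_*:=p-1-\lambda+\chi,\qquad
\vartheta:=\frac{q-p+1}{q_*-p+1}
\]
satisfy $q\le p$, $q_*>\max\{1,q\}$, $\vartheta\le\frac14$, and $q<1$ if
$p<2$. Fix $m\ge2p$ so large that $mq/q_*\le m-p$, and $mq\le m-p$ if $p<2$.
Let $\sigma:=\min\{q_*-\max\{1,q\},\,1-q/q_*\}>0$ and
\[
\phi(r):=1-(1+r_+)^{-\lambda},\qquad\Phi(r):=\int_0^r\phi,\qquad
\psi(r):=(1+r_+)^{\frac{p-1-\lambda}p}.
\]
Note that $\phi(1)(r-1)_+\le\Phi(r)\le r_+$. The first lemma is a version of
\cite[Lemma~2.1]{LSS} with a cut-off function independent of time.

\begin{lemma}\label{energy}
Let $u$ be a solution, $w=(u-l)_+$ with $l\in\R$, let $t_1<t_2$ be regular,
and $\xi\in C_c^\infty(\Omega)$, $0\le\xi\le1$. Then, with
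$Q=\Omega\times(t_1,t_2)$,
\begin{multline*}
\int\Phi(w(t_2))\xi^mdx+\frac1\g\iint_Q|\n\psi(w)|^p\xi^mdx\,dt\\
\le\int w(t_1)\xi^mdx+\g\iint_Qw^q|\n\xi|^p\xi^{m-p}dx\,dt+\int_Q\xi^md\mu_+.
\end{multline*}
\end{lemma}

\begin{proof}
Let $u$ first be a weak solution and $\ba=\A(x,t,u,\n u)$. A subscript
$\delta$ denotes mollification in $(x,t)$. We have
$\partial_tu_\delta-\dv\ba_\delta\le(\mu_+)_\delta$. Multiply by
$\phi(u_\delta-l)\xi^m$, integrate over $Q$, use $0\le\phi\le1$, and let
$\delta\to0$:
\[
\int\Phi(w)\xi^mdx\Big|_{t_1}^{t_2}+\iint_Q\ba\cdot\n(\phi(w)\xi^m)\,dx\,dt
\le\int_Q\xi^md\mu_+.
\]
By \eqref{str} and Young's inequality,
\[
\ba\cdot\n(\phi(w)\xi^m)\ge\tfrac{c_0\lambda}2(1+w)^{-1-\lambda}|\n w|^p\xi^m
-\g\phi(w)^p(1+w)^q|\n\xi|^p\xi^{m-p}.
\]
Since $\phi(w)\le\min\{w,1\}$ and $q\le p$, we have
$\phi(w)^p(1+w)^q\le2^qw^q$, and the assertion follows. For a general
solution apply this to $u_n$. The right hand side converges, as
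$q<p-1+\frac pN$. Hence $\n\psi((u_n-l)_+)$ is bounded in $L^p_{loc}$, and
the left hand side is lower semicontinuous.
\end{proof}

\begin{lemma}\label{step}
Let $u$ be a solution in a cylinder containing $B_\rho\times[t_1,t_2]$, where
$t_1<t_2$ are regular. Let $w=(u-l)_+$, $Q=B_\rho\times(t_1,t_2)$, $d>0$ and
$T:=(t_2-t_1)d^{p-2}\rho^{-p}\le1$. Assume that
\[
\int_{B_\rho}w(t_1)\,dx\le d\rho^N,\qquad\mu_+(Q)\le d\rho^N.
\]
If $p>2$, assume also one of the conditions
\begin{itemize}
\item[\rm(a)] $\iint_Qw^{p-1}dx\,dt\le d\rho^{N+p}$;
\item[\rm(b)] $\int_{B_\rho}w(t)\,dx\le d\rho^N$ for all regular $t\in[t_1,t_2]$.
\end{itemize}
Then, with $\g_0\ge1$ depending only on the data,
\begin{align}
\int_{B_{\rho/2}}w(t)\,dx&\le\g_0d\rho^N
\quad\text{for all regular }t\in[t_1,t_2],\label{i}\\
\int_{t_1}^{t_2}\!\int_{B_{\rho/2}}w^{p-1}dx\,dt&\le\g_0T^\sigma d\rho^{N+p},
\label{ii}\\
\int_{B_{\rho/4}}(w(t_2)-Ld)_+dx&\le\g_0T^{-1}L^{-\sigma}d\rho^N+\g_0\mu_+(Q)
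\quad\text{for }L\ge1.\label{iii}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{scale} we may take $\rho=d=1$, $t_1=0$, $t_2=T$. Fix
$\xi\in C_c^\infty(B_1)$ with $0\le\xi\le1$ and $\xi=1$ on $B_{1/2}$. Put
\[
Z=\iint_Qw^q\xi^{m-p}<\infty,\qquad
S=\sup_{t\text{ regular}}\int(1+w(t))\xi^m,\qquad g=\psi(w)\xi^{m/p}.
\]
Lemma~\ref{energy} gives $S+\iint_Q|\n g|^p\le\g(1+Z)$. Then \eqref{sob} with
$f=(1+w)\xi^m$ gives
\[
X:=\iint_Q(1+w)^{q_*}\xi^{m(1+\chi)}\le\g(1+Z)^{1+\chi}.
\]
We claim that $Z\le\g$. If $p<2$, then $w^q\xi^{m-p}\le(w\xi^m)^q$, so
$Z\le\g S^q\le\g(1+Z)^q$ with $q<1$. Under (a), we use H\"older's inequality
with $q=(1-\vartheta)(p-1)+\vartheta q_*$ and
$\vartheta m(1+\chi)\le\frac m2\le m-p$:
\[
Z\le\Big(\iint_Qw^{p-1}\Big)^{1-\vartheta}X^\vartheta\le\g(1+Z)^{1/2}.
\]
Under (b), \eqref{sob} with $f=1+w$ gives
$\iint_Q(1+w)^{q_*}\xi^m\le\g(1+Z)$, whence $Z\le\g(1+Z)^{q/q_*}$. The claim
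follows in each case, and so $S+X\le\g$. This proves \eqref{i} and, by
H\"older's inequality, \eqref{ii}.

Now apply Lemma~\ref{energy} to $w'=(w-L+1)_+$ on $(t',T)$, with a cut-off
function supported in $B_{1/2}$ and equal to $1$ on $B_{1/4}$. Averaging over
$t'\in(0,T)$, we get
\[
\phi(1)\int_{B_{1/4}}(w(T)-L)_+\le
\int_0^T\!\int_{B_{1/2}}\big(T^{-1}w'+\g(w')^q\big)+\mu_+(Q).
\]
Where $w'>0$ we have $1+w>L$, so $w'+(w')^q\le2L^{-\sigma}(1+w)^{q_*}$.
Together with $X\le\g$ this gives \eqref{iii}.
\end{proof}

We now set up the iteration. If $p>2$, let $\beta=\frac p{p-2}$ and
$\nu=N+p+\beta$. Choose, in this order, the following constants, which depend
only on the data:
\begin{itemize}
\item $\vark\in(0,1]$, with $\g_02^\nu\vark^\sigma\le\frac12$ if $p>2$, and
$\vark=1$ if $p<2$;
\item a power $M$ of $2$, with $M\ge4^p2^{|p-2|}$ and, if $p>2$,
$M^{1/(p-2)}\ge\g_04^\nu$;
\item $L\ge1$ and $\eta\in(0,1)$, with
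$\g_0(2\vark^{-1}L^{-\sigma}+\eta)\le\frac12\omega^N$, where
$\omega:=(2^{|p-2|}M)^{-1/p}$;
\item $\Gamma:=(M/\vark)^{1/|p-2|}$ and $K:=\Gamma\eta^{-1}\log_2(2M)$.
\end{itemize}

Let $u$ be a solution in $Q_{R,\theta}$, where $R=\theta=\infty$ is allowed.
For $0<\tau_0\le\theta/2$ and $j=0,1,2,\dots$ put
\[
\tau_j=M^{-j}\tau_0,\qquad t_j=s-\tau_j,\qquad I_j=(t_j,t_{j+1}),\qquad
E_j(\rho)=\eps_{\rho,\tau_j/\vark}.
\]
We assume that all $t_j$ are regular, which is true for a.e.\ $\tau_0$. Let
$d$ be a positive number with $d\ge2\Gamma\,\W^{K\mu_+}(y,s;R,\theta)$, and set
\begin{align*}
h_j&=2\Gamma\max\{H^{K\mu_+}(\tau;R):\ \tau\in2^{\mathbb Z},\
\tau_{j+1}<\tau\le2\tau_j\},\\
d_j&=\max\big\{2^{-j}d,\ \sup_{i\ge0}2^{-|i-j|}h_i\big\},
\qquad l_0=0,\quad l_{j+1}=l_j+Ld_j.
\end{align*}
(A similar regularization of the increments is used in \cite{AP} for $p<2$.)
We have $h_j\le d$, and $\sum h_j\le2d$ because each $\tau$ occurs for at
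most two values of $j$. Therefore
\[
d_0=d,\qquad d_j\ge h_j,\qquad\tfrac12\le d_{j+1}/d_j\le2,\qquad
\sum_jd_j\le8d.
\]
Define $r_j$ by $E_j(r_j)=d_j$, that is, $r_j^p=\tau_jd_j^{p-2}/\vark$. Then
\begin{equation}\label{radii}
\omega r_j\le r_{j+1}\le r_j/4.
\end{equation}
Assume that $r_0\le R$. Put $R_j=2^{-j}R$ and
\[
\cR_j=\{\rho<\infty:\ r_j\le\rho\le R_j\}\ \text{ if }p>2,\qquad
\cR_j=\{r_j\}\ \text{ if }p<2.
\]

The potential enters the proof only through the estimate
\begin{equation}\label{meas}
\mu_+(B_\rho\times I_j)\le\eta\rho^NE_j(\rho),\qquad\rho\in\cR_j.
\end{equation}
To check it, note that $I_j$ is covered by the $\log_2(2M)$ layers
$(s-\tau,s-\frac\tau2]$ with $\tau$ as in the definition of $h_j$. For these
$\tau$ we have $\Gamma^{-1}\le\eps_{\rho,\tau}/E_j(\rho)\le\Gamma$. If
$\rho\in\cR_j$, then $\rho\le R$ and $E_j(\rho)\ge d_j\ge h_j$, so
$\eps_{\rho,\tau}>H^{K\mu_+}(\tau;R)$. Thus $\rho$ is not admissible, and
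$\mu_+(B_\rho\times(s-\tau,s-\frac\tau2])\le K^{-1}\Gamma\rho^NE_j(\rho)$.
Summing over the layers gives \eqref{meas}.

\begin{proposition}\label{iter}
In the above setting, suppose that the inequality
\begin{equation}\label{ind}
\int_{B_\rho}(u(t_j)-l_j)_+dx\le\rho^NE_j(\rho),\qquad\rho\in\cR_j,
\end{equation}
holds for $j=0$. If $p>2$, suppose also one of the conditions
\begin{itemize}
\item[\rm(A)] $R<\infty$ and
$\iint_{Q_{R,\theta}}u_+^{p-1}dx\,dt\le2^{-\nu}R^{N+p}E_0(R)$;
\item[\rm(B)] $R=\infty$, and for each $j$ there is $\Lambda_j$ such that
$\int_{B_\rho}u_+(t)\,dx\le\Lambda_j\rho^{N+\beta}$ for all $\rho\ge r_j$ and
all regular $t\in[t_j,t_{j+1}]$.
\end{itemize}
Then \eqref{ind} holds for all $j$, and $u(y,s)\le8Ld$.
\end{proposition}

\begin{proof}
Assume \eqref{ind} for some $j$, and let $w=(u-l_j)_+$.

\emph{Step 1. Lemma~\ref{step} applies on $B_\rho\times I_j$, with height
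$E_j(\rho)$, for every $\rho\in\cR_j$.} Here $T=(1-\frac1M)\vark$, so
$\vark/2\le T\le\vark$. In view of \eqref{meas} and \eqref{ind}, it remains
to verify (a) when $p>2$. For $t\in[t_j,t_{j+1}]$ put
\[
Y(\rho,t)=\frac1{\rho^{N+p}E_j(\rho)}\int_{t_j}^t\int_{B_\rho}w^{p-1}.
\]
We must show that $Y(\rho,t_{j+1})\le1$ on $\cR_j$. The denominator is
proportional to $\rho^\nu$. So, by \eqref{ii} and the choice of $\vark$,
\begin{equation}\label{down}
2\rho\in\cR_j,\quad t\text{ regular},\quad Y(2\rho,t)\le1
\quad\Longrightarrow\quad Y(\rho,t)\le\tfrac12.
\end{equation}

Suppose (A) holds. For $R_j/2\le\rho\le R_j$ we have
\[
\rho^{N+p}E_j(\rho)\ge2^{-(j+1)\nu}M^{\frac j{p-2}}R^{N+p}E_0(R)
\ge2^{-\nu}R^{N+p}E_0(R),
\]
so $Y(\rho,t_{j+1})\le1$. Repeated use of \eqref{down} extends this to all of
$\cR_j$.

Suppose (B) holds. By \eqref{meas} we can enlarge $\Lambda_j$ so that also
$\mu_+(B_\rho\times I_j)\le\Lambda_j\rho^{N+\beta}$ for $\rho\ge r_j$. Let
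$t'<t''$ be regular times in $[t_j,t_{j+1}]$ with
$(t''-t')\Lambda_j^{p-2}\le1$. Lemma~\ref{step}, case (b), applied on
$B_{2\rho}\times(t',t'')$ with height $\Lambda_j(2\rho)^\beta$, gives
\[
Y(\rho,t'')-Y(\rho,t')\le C(t''-t')^\sigma
\]
with $C$ independent of $\rho\ge r_j$. Hence
$F(t)=\sup_{\rho\ge r_j}Y(\rho,t)$ is finite and continuous, and $F(t_j)=0$.
By \eqref{down}, $F$ takes no value in $(\frac12,1]$ at a regular time. These
times are dense, so $F\le\frac12$.

\emph{Step 2. Proof of \eqref{ind} for $j+1$.} Let $\rho\in\cR_{j+1}$. If
$\rho\le r_j/4$, which is always the case for $p<2$, we use \eqref{iii} with
radius $r_j$, together with \eqref{meas} and \eqref{radii}:
\[
\int_{B_\rho}(u(t_{j+1})-l_{j+1})_+\le
\g_0(2\vark^{-1}L^{-\sigma}+\eta)d_jr_j^N\le d_{j+1}r_{j+1}^N
\le\rho^NE_{j+1}(\rho).
\]
If $\rho>r_j/4$, then $p>2$, and $\rho'=\max\{2\rho,r_j\}$ lies in $\cR_j$
and satisfies $\rho'\le4\rho$. By \eqref{i} with radius $\rho'$,
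\[
\int_{B_\rho}w(t_{j+1})\le\g_04^\nu\rho^NE_j(\rho)
=\g_04^\nu M^{-\frac1{p-2}}\rho^NE_{j+1}(\rho)\le\rho^NE_{j+1}(\rho).
\]
As $l_{j+1}\ge l_j$, this completes the induction.

\emph{Step 3. The value at $(y,s)$.} Fix $e>0$ and define $\rho_j$ by
$E_j(\rho_j)=e$. Then $\rho_j=c\tau_j^{1/p}$ with $c$ independent of $j$. For
large $j$ we have $d_j\le e$. If $p>2$, then $\rho_j\in\cR_j$ for large $j$,
because $M^{1/p}\ge4$. If $p<2$, then $\rho_j\le r_j$ and, since $k>0$,
\[
d_jr_j^N=\tau_j^{N/p}d_j^{k/p}\le\tau_j^{N/p}e^{k/p}=e\rho_j^N.
\]
In both cases \eqref{i} shows that the mean of $(u-8Ld)_+$ over
$B_{\rho_j/2}\times I_j$ is at most $\g e$. So $u\le8Ld+2\g e$ on at least
half of this cylinder. The cylinder fills a fraction, independent of $j$, of
$Q_{r,r^p}$ with $r=(1+c)\tau_j^{1/p}$. By \eqref{value},
$u(y,s)\le8Ld+2\g e$, and we let $e\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{upper}]
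Let $D=\eps_{R,\theta}+{\mathcal M}+\W^{K\mu_+}(y,s;R,\theta)$, which we may
assume finite. Below, $\Lambda$ is a large constant depending on the data,
and $\tau_0$ is chosen so that all $t_j$ are regular.

Let $p>2$ and $\tau_*=R^p(\Lambda D)^{2-p}\le\Lambda^{2-p}\theta\le\theta/2$.
By Chebyshev's inequality there is $\tau_0\in(\tau_*/2,\tau_*)$ with
\[
\int_{B_R}u_+(t_0)^{p-1}\le4R^{N+p}D/\tau_*=4R^N\Lambda^{p-2}D^{p-1}.
\]
Hence $\int_{B_R}u_+(t_0)\le\g\Lambda^{\frac{p-2}{p-1}}DR^N$. Take
$d=E_0(R)$. Then $\g^{-1}\Lambda D\le d\le\g\Lambda D$, $r_0=R$ and
$\cR_0=\{R\}$. For large $\Lambda$ we have $d\ge2\Gamma D$, and both (A) and
\eqref{ind} with $j=0$ hold.

Let $p<2$. There is $\tau_0\in(\theta/4,\theta/2)$ with
$\int_{B_R}u_+(t_0)\le8\theta^{N/p}D^{k/p}$. Take $d=\Lambda D\ge2\Gamma D$.
Then $r_0\le R$, because $d\ge\eps_{R,\theta}$. Moreover
$dr_0^N=\tau_0^{N/p}(\Lambda D)^{k/p}$, so \eqref{ind} with $j=0$ holds for
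large $\Lambda$.

In both cases Proposition~\ref{iter} gives $u(y,s)\le\g D$. Finally, $-u$
solves an equation of the same type with the measure $-\mu$.
\end{proof}

\section{Proof of Theorem~\ref{lower}}\label{s3}

We use the expansion of positivity
\cite[Chapter~4, Propositions~4.1 and~5.1]{DGV} in the following form.

\begin{lemma}\label{EP}
There is $L_0=L_0(N)\ge2$, and for each $\alpha\in(0,1)$ there are $\eta_0>0$
and $0<a<b$ depending on $\alpha$ and the data, such that the following
holds. Let $z\ge0$ be a weak solution of \eqref{e0} with $\mu=0$ in
$B_{L_0\rho}\times(t_0,\infty)$, continuous in $t$ with values in
$L^2_{loc}$. If $t_1>t_0$, $h>0$ and
$|\{z(t_1)\ge h\}\cap B_\rho|\ge\alpha|B_\rho|$, then
\[
z\ge\eta_0h\quad\text{a.e.\ in }
B_\rho\times(t_1+ah^{2-p}\rho^p,\ t_1+bh^{2-p}\rho^p).
\]
\end{lemma}

Let $\A=\A(x,t,\zeta)$ satisfy \eqref{str} and be monotone in $\zeta$. For a
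ball $B$ and a bounded $f\ge0$, the problem
\begin{equation}\label{dir}
z_t-\dv\A(x,t,\n z)=f\ \text{ in }B\times(0,\infty),\qquad
z=0\ \text{ on the parabolic boundary}
\end{equation}
has a unique solution, which belongs to
$C([0,T];L^2(B))\cap L^p(0,T;W_0^{1,p}(B))$ for all $T$ and is nonnegative
\cite[Chapter~2]{Li}.

\begin{lemma}\label{level}
There are $T_*,\alpha\in(0,1)$ and $h_*>0$, depending only on the data, with
the following property. If $B=B_{2L_0}$, $f$ vanishes outside
$B_1\times(0,\frac23T_*)$ and $\iint f=1$, then the solution of \eqref{dir}
satisfies
\[
|\{z(t)\ge h_*\}\cap B_2|\ge\alpha|B_2|\qquad
\text{for }\tfrac79T_*\le t\le T_*.
\]
\end{lemma}

\begin{proof}
Testing with $\phi(z)$ gives
$\sup_t\int\Phi(z(t))+\iint(1+z)^{-1-\lambda}|\n z|^p\le\g$. Applying
\eqref{sob} to $\psi(z)-1$ and $1+z$, we get
$\int_0^1\!\int_B(1+z)^{q_*}\le\g$. By H\"older's inequality,
\[
\int_0^{T_*}\!\!\int_B|\n z|^{p-1}\le
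\g\Big(\int_0^{T_*}\!\!\int_B(1+z)^q\Big)^{1/p}\le\g T_*^{\sigma/p}.
\]
Test \eqref{dir} with a cut-off function $\xi(x)$ supported in $B_2$ and
equal to $1$ on $B_1$. For $\frac23T_*\le t\le T_*$ this gives
$\int_{B_2}z(t)\ge1-\g T_*^{\sigma/p}\ge\frac12$, once $T_*$ is fixed small
enough.

For some $t'\in(\frac23T_*,\frac79T_*)$ we have $\int z(t')^{q_*}\le\g/T_*$.
This bound persists for $t\ge t'$, since $f=0$ there (test with increasing
Lipschitz approximations of $z^{q_*-1}$). With $h_*=1/(4|B_2|)$ we conclude
that
\[
\tfrac14\le\int_{\{z(t)\ge h_*\}\cap B_2}z(t)\le
(\g/T_*)^{1/q_*}\,|\{z(t)\ge h_*\}\cap B_2|^{1-1/q_*}.\qedhere
\]
\end{proof}

\begin{lemma}\label{mass}
There are $L_1,K_1\ge1$ and $\eta_1>0$, depending only on the data, with the
following property. If $v\ge0$ is a weak solution of \eqref{e0} in
$Q_{L_1\rho,2\tau}$ with $\mu\ge0$, and
\[
\mu\big(B_\rho\times(s-\tau,s-\tfrac\tau3)\big)>K_1\rho^N\eps_{\rho,\tau},
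\]
then $v\ge\eta_1\eps_{\rho,\tau}$ a.e.\ in $Q_{\rho,\tau/9}$.
\end{lemma}

\begin{proof}
By \eqref{scale} we may take $\rho=\tau=s=1$.

\emph{Step 1. Reduction to a monotone operator.} Let $e=\n v$ and
$\ba=\A(x,t,v,e)$. Where $e\ne0$, put
\[
G=(\ba\cdot e)^{\frac{2-p}p}\Big[\frac{\ba\otimes\ba}{\ba\cdot e}
+|e|^{p-2}\Big({\rm Id}-\frac{e\otimes e}{|e|^2}\Big)\Big],
\]
and put $G={\rm Id}$ at all other points of $\R^{N+1}$. Splitting $\zeta$
into components parallel and orthogonal to $e$, we see from \eqref{str} that
$\g^{-1}|\zeta|^2\le G\zeta\cdot\zeta\le\g|\zeta|^2$. The field
$(G\zeta\cdot\zeta)^{(p-2)/2}G\zeta$ is the gradient of a convex function of
$\zeta$. It satisfies \eqref{str} with constants depending on the data, and
it equals $\ba$ at $\zeta=e$. From now on $\A(x,t,\zeta)$ denotes this field.

\emph{Step 2. A function $z$ with $z\ge\eta_1$ a.e.\ in
$B_1\times(\frac89,1)$.} For small $\delta$ the mollified measure
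$\mu_\delta$ has mass greater than $K_1$ in $B_1\times(0,\frac23)$. We choose
$f$ with $0\le f\le\mu_\delta$ and a ball $B$, and let $z$ solve \eqref{dir}.

If $p<2$, take $K_1=1$, $r=T_*^{-1/k}$ and $B=B_{2L_0r}$. Let $f$ be the
multiple of $\mu_\delta\mathbf 1_{B_1\times(0,2/3)}$ with integral $1$. We
apply Lemma~\ref{level} after the scaling \eqref{scale} with radius $r$ and
height $r^{-N}$. It gives $|\{z(t_1)\ge h\}\cap B_{2r}|\ge\alpha|B_{2r}|$ for
all $t_1\in[\frac79,1]$ and $h\le h_*r^{-N}$. Fix such an $h$ with
$bh^{2-p}(2r)^p\le\frac19$. Lemma~\ref{EP}, used for all these $t_1$, gives
$z\ge\eta_0h$ a.e.\ in $B_1\times(\frac89,1)$.

If $p>2$, take $B=B_{2L_0}$, an integer $n_0\ge3$, $d=(n_0T_*)^{1/(p-2)}$ and
$K_1=n_0d$. Divide $(0,\frac23)$ into $n_0$ equal intervals. For one of them,
say $J$, the mass of $\mu_\delta$ in $B_1\times J$ exceeds $d$. Let $f$ be
the multiple of $\mu_\delta\mathbf 1_{B_1\times J}$ with integral $d$. We
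apply Lemma~\ref{level} after scaling with radius $1$ and height $d$. It gives
\[
|\{z(t_1)\ge h_*d\}\cap B_2|\ge\alpha|B_2|\qquad\text{at }
t_1=\inf J+\tfrac1{n_0}\le\tfrac79.
\]
For $t\in(\frac89,1)$ define $h$ by $\frac{a+b}2\,2^ph^{2-p}=t-t_1$. Since
$\frac19<t-t_1<1$, we have $\g^{-1}\le h\le\g$ with $\g$ independent of
$n_0$. Fix $n_0$ so large that $h_*d\ge\g$. Then Lemma~\ref{EP} gives
$z\ge\eta_0/\g$ a.e.\ in $B_2$ for times near $t$.

In both cases $\eta_1$ and $B$ depend only on the data. Let $L_1$ be the
radius of $B$ plus one.

\emph{Step 3. Comparison.} Fix $t''<1$ and let $g=z-v_\delta$ in
$B\times(0,t'')$. Then $g_+$ vanishes on the parabolic boundary, and
$g_t-\dv(\A(x,t,\n z)-\ba_\delta)=f-\mu_\delta\le0$. Test with
$\min\{g_+,1\}$. With $\Theta(r)=\int_0^r\min\{r'_+,1\}\,dr'$ and
$E_t=\{0<g<1\}\cap(B\times(0,t))$ we obtain, for $t\le t''$,
\[
\int_B\Theta(g(t))+\iint_{E_t}\big(\A(x,t,\n z)-\ba_\delta\big)\cdot\n g\le0.
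\]
By \eqref{str} and Young's inequality, $\|\n g\|_{L^p(E_{t''})}$ is bounded
independently of $\delta$. By monotonicity,
\[
\sup_{t\le t''}\int_B\Theta(g(t))\le
\|\A(x,t,\n v_\delta)-\ba_\delta\|_{L^{p/(p-1)}(B\times(0,t''))}
\|\n g\|_{L^p(E_{t''})},
\]
and this tends to $0$ as $\delta\to0$. By Step 2,
$\Theta(\eta_1-v_\delta)\to0$ in $L^1(B_1\times(\frac89,t''))$. Hence
$v\ge\eta_1$ a.e.\ there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
Let $u$ be a nonnegative supersolution in $Q_{L_1R,2\theta}$. Take any finite
set of integers $i$ with $2^{-i}\le\theta$, and radii $\rho_i\le R$
admissible for $(\mu/2K_1,2^{-i})$. Put $h_i=\eps_{\rho_i,2^{-i}}$. It is
enough to show that $u\ge\g^{-1}\sum h_i$ a.e.\ in some cylinder
$Q_{\rho,\tau}$.

Let $\varsigma=2^{1/(2|p-2|)}$. Call $i$ \emph{dominant} if
$h_i\ge\varsigma^{-|i-i'|}h_{i'}$ for all $i'$. Given any $i$, an index $i'$
which maximizes $\varsigma^{-|i-i'|}h_{i'}$ is dominant, by the triangle
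inequality, and $h_i\le\varsigma^{-|i-i'|}h_{i'}$. Hence
$\sum h_i\le\g\sum_{i\text{ dominant}}h_i$. If $i<i'$ are both dominant, then
\[
(\rho_{i'}/\rho_i)^p=2^{i-i'}(h_{i'}/h_i)^{p-2}\le2^{(i-i')/2}.
\]
Fix an integer $\ell\ge5$ with $2^{\ell/2p}\ge L_1$. For a suitable residue
class modulo $\ell$, the dominant indices $i_1<\dots<i_J$ in that class
satisfy $\sum h_i\le\g(h_{i_1}+\dots+h_{i_J})$. For two consecutive ones,
$i<i'$, we have
\[
Q_{L_1\rho_{i'},\,2^{1-i'}}\subset Q_{\rho_i,\,2^{-i}/9}.
\]
Since $\mu_n\to\mu$ weakly, for large $n$ and all $i$ in our finite set,
\[
\mu_n\big(B_{\rho_i}\times(s-2^{-i},s-\tfrac132^{-i})\big)>K_1\rho_i^Nh_i.
\]
Apply Lemma~\ref{mass} to $u_n$ at the scale $i_1$, then to
$u_n-\eta_1h_{i_1}$ at the scale $i_2$, and so on. This gives
$u_n\ge\eta_1(h_{i_1}+\dots+h_{i_J})$ a.e.\ in
$Q_{\rho_{i_J},2^{-i_J}/9}$. It remains to let $n\to\infty$.
\end{proof}

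\section{Proofs of Theorem~\ref{main}, Corollary~\ref{cor} and
Proposition~\ref{sub}}\label{s4}

For $p>2$ the next lemma is a form of Kuusi's weak Harnack inequality
\cite{Ku}.

\begin{lemma}\label{WH}
Let $u$ be a nonnegative supersolution in $Q_{L_1\rho,2\tau}$ with
$\essinf_{Q_{\rho,\tau/9}}u<\eta_1\eps_{\rho,\tau}$, and let
$J=(s-\tau,s-\frac\tau3)$. Then
\[
\mu(B_\rho\times J)\le K_1\rho^N\eps_{\rho,\tau},\qquad
\int_{B_\rho}u(t')\,dx\le K_1\rho^N\eps_{\rho,\tau}\quad
\text{for regular }t'\in J.
\]
\end{lemma}

\begin{proof}
If the first inequality fails, Lemma~\ref{mass} applies to $u_n$ for large
$n$. If the second fails, it applies to $u_n\mathbf 1_{\{t>t'\}}$, which is a
weak solution with the measure
$\mu_n\mathbf 1_{\{t>t'\}}+u_n(t')\,dx\otimes\delta_{t'}$. Either way
$u_n\ge\eta_1\eps_{\rho,\tau}$ a.e.\ in $Q_{\rho,\tau/9}$ for large $n$,
contrary to the hypothesis.
\end{proof}

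\begin{proof}[Proof of Theorem~\ref{main}]
The lower estimate follows from Theorem~\ref{lower} as $R,\theta\to\infty$.

For the upper one, assume that $\W^{K\mu}(y,s)<\infty$. We use
Proposition~\ref{iter} with $R=\theta=\infty$, with any
$d>2\Gamma\W^{K\mu}(y,s)$, and with $\tau_0$ so large that $u(t_0)=0$. Then
\eqref{ind} holds for $j=0$. If $p>2$ we must check (B). Let
$t\in[t_j,t_{j+1}]$ be regular and $\tau=2(s-t)$. For $\rho\ge1$,
\[
\essinf_{Q_{\rho,\tau/9}}u\le\essinf_{Q_{1,\tau_{j+1}/5}}u<\infty,
\]
while $\eps_{\rho,\tau}\ge\eps_{\rho,2\tau_j}\to\infty$ as $\rho\to\infty$.
So Lemma~\ref{WH} gives
$\int_{B_\rho}u(t)\le K_1\rho^N\eps_{\rho,2\tau_{j+1}}$ for all $\rho$ above
a threshold independent of $t$. This implies (B). Thus $u(y,s)\le8Ld$, and we
let $d$ decrease to $2\Gamma\W^{K\mu}(y,s)$.

Finally, let $p<2$ and $c\ge1$. We have
$\rho^N\eps_{\rho,\tau}=(\rho^k/\tau)^{1/(p-2)}$. So if $\rho$ is admissible
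for $(c\mu,\tau)$, then $\rho'=c^{(2-p)/k}\rho\ge\rho$ is admissible for
$(\mu,\tau)$, and $\eps_{\rho,\tau}=c^{p/k}\eps_{\rho',\tau}$. Hence
$\W^{c\mu}\le c^{p/k}\W^\mu$ for every $\mu\ge0$, which gives the last
assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By Theorems~\ref{upper} and \ref{lower}, it suffices to show that
${\mathcal M}\le\g\eps_{R,\theta}$. Apply Lemma~\ref{WH} with $s+\theta$ in
place of $s$, $\rho=2R$ and $\tau=\frac52\theta$. Then
$J=(s-\frac32\theta,s+\frac16\theta)$, and
\[
\mu(B_{2R}\times J)\le\g R^N\eps_{R,\theta},\qquad
\int_{B_{2R}}u(t)\le\g R^N\eps_{R,\theta}\quad\text{for regular }t\in J.
\]
For $p<2$ this is enough, because
$R^N\eps_{R,\theta}=\theta^{N/p}\eps_{R,\theta}^{k/p}$. For $p>2$, cover
$[s-\theta,s]$ by a bounded number of subintervals of $J$ on which
Lemma~\ref{step}, case (b), applies with radius $2R$ and height
$\g\eps_{R,\theta}$. Then add the estimates \eqref{ii}.
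\end{proof}

\begin{proof}[Proof of Proposition~\ref{sub}]
Now $p<2$ and $k\le0$. Fix $t_*>0$ and a finite set $X\subset\R^N$, and let
$U_r=\{x:\operatorname{dist}(x,X)<r\}$. Let $\ell\in\mathbb N$, and let
$0\le f\in C_c^\infty(U_{4^{-\ell}}\times(0,\infty))$ with
$\iint f\le\|\mu\|$, the total mass of $\mu$. Below, $C$ does not depend on
$\ell$ or $f$.

The function $u=u_f$ is nonnegative and $\int u(t)\le\|\mu\|$. For $d>0$,
test the equation with $1-(1+u/d)^{-(2-p)/(p-1)}$. This gives
$\iint(d+u)^{-1/(p-1)}|\n u|^p\le Cd^{-(2-p)/(p-1)}$. By H\"older's
inequality, for every measurable set $E$,
\begin{equation}\label{flux}
\iint_E|\n u|^{p-1}\le Cd^{\frac{p-2}p}\Big(\iint_E(d+u)\Big)^{1/p}.
\end{equation}
The sets $E_r=(U_{2r}\setminus U_r)\times(0,t_*)$ with $r=2^{-j}$,
$\ell\le j<2\ell$, are disjoint. So $\iint_{E_r}u\le C/\ell$ for one of them.
Also $|E_r|\le Cr^N$. Taking $d=r^{-N}/\ell$ in \eqref{flux}, we get
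\[
\frac1r\iint_{E_r}|\n u|^{p-1}\le Cr^{-\frac kp}\ell^{-\frac{p-1}p}
\le C\ell^{-\frac{p-1}p}.
\]
Let $\xi=\min\{1,(r^{-1}\operatorname{dist}(x,X)-1)_+\}$, so that $f\xi=0$.
Test the equation with $\xi\min\{u/\delta,1\}$ and let $\delta\to0$. We obtain
\[
\int_{\R^N\setminus U_{2r}}u(t)\,dx\le C\ell^{-\frac{p-1}p},\qquad0<t\le t_*.
\]
Since $|U_{2r}|\le C2^{-\ell N}$, it follows that $u_f\to0$ in measure on
$\R^N\times(0,t_*)$ as $\ell\to\infty$, uniformly in $f$.

The measure $\mu$ is a weak limit of finite sums of point masses with the
same total mass. Each such sum is a weak limit of functions $f$ as above,
with $\ell\to\infty$. A diagonal argument and a passage to a subsequence give
the functions $f_n$. Then $F(\mu;\cdot)\le\liminf u_{f_n}=0$ a.e.

For the last assertion let $\mu$ be the point mass $2\g$ at $(0,1)$. If
$|y|<1$ and $\frac32<s<2$, then for large $n$ the radius $1$ is admissible
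for $(f_n/\g,1)$. Hence $\W^{f_n/\g}(y,s)\ge1$, although $u_{f_n}\to0$ a.e.
\end{proof}

\end{document}
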